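\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\defi}[1]{{\upshape\sffamily #1}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{question}[proposition]{Question}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Four squares with prescribed denominators]{Sums of four squares with prescribed denominators, and quaternionic bundles on $\P^2$}
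\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Hilbert's seventeenth problem for ternary forms with the least possible number of squares and with a prescribed denominator. Let $F$ be any nonconstant positive definite ternary form, and let $f$ be a nonnegative one. We prove that $fF^N$ is a sum of four squares of forms for all large $N$, and that $fF^{2N}$ is a sum of three squares for large $N$ exactly when $f$ is a sum of three squares of rational functions. In particular, every large power of a positive definite ternary form is a sum of four squares. These results follow from a classification of quaternionic bundles on the complement of a plane curve without real points. The main step shows that modifications along the curve reach every small deformation of a bundle.
\end{abstract}

\maketitle

\section{Introduction}

Two refinements of Hilbert's seventeenth problem have long histories. One asks how many squares are needed to represent a nonnegative polynomial, and the other asks which denominators can be used. In this paper we show that, for ternary forms, the best answers to the two questions hold simultaneously.

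By a \defi{form} we mean a homogeneous element of $\R[x,y,z]$. A form is \defi{nonnegative} if it takes no negative value, and \defi{definite} if it is positive on $\R^3\setminus\{0\}$. The \defi{length} of a form is the least number of forms whose squares add up to it, or $\infty$ if it is not a sum of squares.

\begin{question}\label{question}
Let $f$ be a nonnegative form and let $F$ be a nonconstant definite form. What is the length of $fF^N$ when $N$ is large?
\end{question}

Earlier work controls either the number of squares or the denominator. Hilbert \cite{Hilbert}, with an observation of Landau \cite{Landau}, showed that $f$ is a sum of four squares of rational functions. Cassels, Ellison and Pfister \cite{CEP} showed that the Motzkin sextic needs all four. Hilbert's denominator is produced from $f$ by a descent, and cannot be chosen in advance. There are also bounds when the denominator may be any function without real zeros; see Mah\'e \cite{Mahe} and Kowalczyk \cite{Kowalczyk}.

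In the other direction, Reznick \cite{Reznick95} proved that $f\cdot(x^2+y^2+z^2)^N$ is a sum of squares when $f$ is definite and $N$ is large. Scheiderer \cite{Sche06} proved that $fF^N$ is a sum of squares for large $N$ in the full generality of Question~\ref{question}. This is the closest result to ours. It does not bound the length independently of $f$, and no such bound holds for sums of squares in general: some sums of squares of degree $2e$ have length at least $e+1$ (see \cite{Sche17,BDS}).

Our approach is through ideal theory. A sum of four squares is the norm of a quaternion. Every nonnegative form is the norm of an \emph{ideal} of quaternions, and one would like this ideal to become principal once $F$ is inverted. Such ideals are vector bundles on the complex projective plane with an extra structure, a point of view developed by Knus, Parimala and Sridharan \cite{KPS}. If one inverts a linear form, then many ideals remain nonprincipal \cite{OS,KPS}. If $F$ is definite, however, the quaternions split on the curve $F=0$, and a bundle can be modified along that curve without changing it elsewhere. We use these modifications to construct vector fields on the moduli space, and we show that their Lie brackets span the tangent space. The orbit theorem of control theory \cite{Chow,Sussmann,Stefan} then shows that the ideal class is constant in families.

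\subsection{Overview of results}
Our first result answers Question~\ref{question}.

\begin{theorem}\label{thm:main}
Let $F$ be a nonconstant definite form and let $f$ be a nonnegative form.
\begin{enumerate}
\item For all sufficiently large $N$, the form $fF^N$ is a sum of four squares of forms.
\item If $f$ is a sum of $k$ squares in $\R(x,y,z)$, then $fF^{2N}$ is a sum of $k$ squares of forms for all sufficiently large $N$.
\end{enumerate}
\end{theorem}

The converse of (2) is obvious. Applying (2) to $f$ and to $fF$, we see that for large $N$ the length of $fF^N$ equals the number of squares that it needs in $\R(x,y,z)$. Part (2) is an analogue of Cassels' theorem for polynomials in one variable \cite{Cassels}. There is no restriction on the degree or the singularities of $F$, and the proof does not use the results of Reznick or Scheiderer.

Let $A_F$ be the degree zero part of $\R[x,y,z][1/F]$. It is the coordinate ring of the affine surface $X=\P^2\setminus\{F=0\}$.

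\begin{corollary}\label{cor:main}
Let $F$ be a nonconstant definite form.
\begin{enumerate}
\item Every sufficiently large power of $F$ is a sum of four squares of forms.
\item An element of $A_F$ that is a sum of $k$ squares in the fraction field is a sum of $k$ squares in $A_F$. The Pythagoras number of $A_F$ is $4$.
\end{enumerate}
\end{corollary}

By contrast, the Pythagoras number is infinite for $\R[x,y]$ \cite{CDLR} and for many other real surfaces \cite{BGK}.

Both statements come from the following classification. Quaternionic bundles, and the trivial quaternionic bundle $\sH$, are defined in \S\ref{subsec:sheaves}.

\begin{theorem}\label{thm:bundles}
Let $F$ be a nonconstant definite form. Every quaternionic bundle $E$ on $\P^2$ is isomorphic over $X$ to $\sH(k)$, where $c_1(E)=2k$.
\end{theorem}

We construct the modifications in \S\ref{sec:mod} and prove constancy in families in \S\ref{sec:rigid}. Theorem~\ref{thm:bundles} is proved in \S\ref{sec:class}, and the results on sums of squares in \S\ref{sec:squares}.

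\section{Background and setup}\label{sec:setup}

This section fixes our conventions and collects what we need about curves without real points. Each irreducible factor of a definite form is definite up to sign, and Theorem~\ref{thm:bundles} for one factor implies it for the product. So, until \S\ref{sec:squares}, we assume that $F$ is definite and irreducible over $\R$. Its degree $d$ is even. The curve $\Gamma=\{F=0\}$ has no real points. Its complexification is reduced, and is either irreducible or the union of two conjugate components. We put $\sN=\O(\Gamma)|_\Gamma\cong\O_\Gamma(d)$.

\subsection{Real and quaternionic sheaves}\label{subsec:sheaves}
Let $Y$ be a projective scheme over $\R$. A \defi{real} (respectively \defi{quaternionic}) sheaf on $Y$ is a coherent sheaf on $Y_\C$ with an antilinear map $J$, covering complex conjugation, such that $J^2=1$ (respectively $J^2=-1$). Real sheaves are the same as coherent sheaves on $Y$. Quaternionic sheaves are the same as coherent modules over $\HH\otimes_\R\O_Y$, where $\HH$ denotes Hamilton's quaternions. The tensor product of two quaternionic sheaves is real. A section is \defi{real} if it is fixed by $J$, and a homomorphism is real if it commutes with $J$.

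Ranks, degrees and dimensions of cohomology groups are computed over $\C$. The cohomology of a real sheaf is spanned by its real elements. The cohomology groups of a quaternionic sheaf are vector spaces over $\HH$, so they have even dimension.

\begin{definition}
A \defi{quaternionic bundle} is a locally free quaternionic sheaf $E$ of rank $2$ on $\P^2$. It is \defi{normalized} if $c_1(E)=0$. Two quaternionic bundles are \defi{isomorphic over $X$} if there is a real algebraic isomorphism between their restrictions to $X_\C$.
\end{definition}

\begin{example}\label{ex:H}
Let $\sH=\O^2$, with $J(A,B)=(-\bar B,\bar A)$. A section $s$ of a quaternionic sheaf gives a real map $(s,Js)$ from $\sH$ to that sheaf. The real maps $\sH(k)\to\sH(l)$ are the matrices
\begin{equation}\label{eqn:matrix}
\begin{pmatrix}A&-\bar B\\ B&\bar A\end{pmatrix},
\end{equation}
where $A$ and $B$ are complex forms of degree $l-k$. The determinant $A\bar A+B\bar B$ is a sum of four squares of real forms. It is a sum of three squares if the trace is zero.
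\end{example}

\begin{lemma}\label{lem:stable}
Let $E$ be a quaternionic bundle. Then $c_1(E)$ is even. If $E$ is normalized, then $c_2(E)$ is even, and $E$ is stable unless $E\cong\sH$.
\end{lemma}

\begin{proof}
If $u\ne0$ is a vector in the fiber over a real point, then $u\wedge Ju$ is a nonzero real vector of $\det E$. As the nonzero vectors $u$ form a connected set, this orients $\det E$ over $\P^2(\R)$. Hence $c_1(E)$ is even.

Let $E$ be normalized. Then $\chi(E)=2-c_2(E)$ is even. If $E$ is not stable, it has a section $s\neq0$. The constant $s\wedge Js$ is nonzero, as we see at a real point where $s$ does not vanish. Thus $(s,Js)$ is an isomorphism.
\end{proof}

For normalized $E$ we fix a real trivialization of $\det E$. We write $\g$ for the real sheaf of traceless endomorphisms of $E$, and we identify it with $\Sym^2E$ by letting $s^2$ act as $w\mapsto(s\wedge w)s$.

\subsection{Families and moduli}\label{subsec:moduli}
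A \defi{family} of quaternionic bundles over a real analytic manifold $S$ is given, locally on $S$, by a holomorphic bundle of rank $2$ on $S_\C\times\P^2(\C)$ with an antiholomorphic $J$, covering conjugation, such that $J^2=-1$. Here $S_\C$ is a small complexification of $S$. We shrink parameter spaces without comment.

For $n\ge2$, the moduli space $M(n)$ of stable bundles of rank $2$ on $\P^2_\C$ with $c_1=0$ and $c_2=n$ is a smooth irreducible variety \cite{Barth}, \cite[Ch.~II, \S4]{OSS}. Its tangent space at $E$ is $H^1(\g)$, and it carries a universal bundle locally in the analytic topology.

Conjugation acts on $M(n)$ and fixes the point given by a stable normalized quaternionic bundle $E$. Let $T$ be a small ball around this point in the fixed locus, with center $0$. Stable bundles have only scalar endomorphisms, so $J$ extends to the local universal bundle. The square of the extension is $-u$, where $u$ is a real analytic function on $T$ with $u(0)=1$. Dividing the extension by $\sqrt u$, we obtain a family $\sE$ of quaternionic bundles over $T$, which we call the \defi{universal family} at $E$.

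Every family of quaternionic bundles through $E$ is locally the pullback of $\sE$ by a real analytic map to $T$. Indeed, its classifying map commutes with conjugation. The homomorphisms from the pullback of $\sE$ to the given family form a real line bundle on the base, and a real generator of that line bundle is the required isomorphism.

\subsection{Line bundles on curves without real points}
All closed points of such a curve have degree $2$. A real or quaternionic line bundle has the same degree on two conjugate components. In particular, if such a bundle on $\Gamma$ has negative degree, then it has no nonzero section.

\begin{lemma}\label{lem:curve}
Let $C$ be an integral projective curve over $\R$ without real points.
\begin{enumerate}
\item There is a quaternionic line bundle of degree $\delta$ on $C$ if and only if $\delta\equiv\chi(\O_C)\pmod 2$.
\item Every real line bundle of degree $0$ on $C$ is the square of a real line bundle.
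\end{enumerate}
\end{lemma}

\begin{proof}
(1) The congruence is necessary because the Euler characteristic is even. Since we may twist by smooth closed points, it remains to find one quaternionic line bundle. The conic $x^2+y^2+z^2=0$ has one, namely $\O_{\P^1}(1)$, so it suffices to map $C$ to this conic.

By Witt's theorem \cite{Witt}, the element $-1$ is a sum of two squares in the function field of a real curve without real points. The conic therefore has a point over $\R(C)$, and satisfies weak approximation over that field. At each singular point $p$ of $C$, the complete local ring contains a square root $i$ of $-1$. Choose a point $(1:a:b)$ over $\R(C)$ that is close to $(1:i:0)$ at every place above every such $p$. Then $a-i$ and $b$ lie in the conductor of $\widehat\O_{C,p}$, so $a,b\in\O_{C,p}$. The resulting rational map is defined at the singular points, and hence everywhere.

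(2) Write the bundle as $\O(\sum_{i=1}^m p_i-\sum_{i=1}^m q_i)$ with smooth closed points $p_i,q_i$, and lift all of these points to a single component of $C_\C$. This shows that the bundle is the norm of an element of the identity component of $\operatorname{Pic}(C_\C)$. That group is divisible.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $\delta\equiv\chi(\O_\Gamma)\pmod2$. Let $L_1,\dots,L_k$ be real or quaternionic line bundles on $\Gamma$, and let $e_1,\dots,e_k\in\{\pm1\}$ satisfy $\chi(L_i)+e_i\delta\ge0$. Then there is a quaternionic line bundle $Q$ of degree $\delta$ with $H^1(Q^{e_i}\otimes L_i)=0$ for all $i$.
\end{lemma}

\begin{proof}
We first claim that, for a real or quaternionic line bundle $L$, there is a smooth closed point $p$ with $h^1(L(p))=\max(h^1(L)-2,0)$. Put $W=H^0(\omega_\Gamma\otimes L^{-1})$. By duality, we need evaluation at the two complex points over $p$ to have rank $\min(2,\dim W)$ on $W$. If $W\ne0$, then the rank is positive for general $p$. This suffices when $L$ is quaternionic, since the rank is then even. If $L$ is real and $\dim W\geq 2$, then the ratio of two independent real sections lies in $\R(\Gamma)\setminus\R$. We take $p$ where this ratio has a nonreal value.

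Now suppose that $\chi(L)\ge0$. For large $m$ and smooth closed points $q_1,\dots,q_m$, the bundle $L(-\sum q_j)$ has no sections, so its $h^1$ is at most $2m$. By the claim there are $p_1,\dots,p_m$ such that
\[
H^1\bigl(L(\textstyle\sum p_j-\sum q_j)\bigr)=0.
\]
Let $U$ be the set of smooth points of $\Gamma_\C$ on one component. Our tuples of points are parametrized by the connected manifold $U^{2m}$, and the vanishing holds outside a proper closed real analytic subset. Apply this to each $L=Q_0^{e_i}\otimes L_i$, where $Q_0$ is any quaternionic line bundle of degree $\delta$. Then $Q=Q_0(\sum p_j-\sum q_j)$ works for a general tuple.
\end{proof}

\subsection{Regular bundles on $\Gamma$}\label{subsec:regular}
If $d\ge4$, let $\Lambda=\O_\Gamma(1)$. If $d=2$, then $\Gamma_\C\cong\P^1$, and we let $\Lambda$ be the quaternionic line bundle of degree $1$. Thus $\Lambda$ is the hyperplane bundle for an embedding of $\Gamma_\C$ in $\P^2$ or $\P^1$. We call a vector bundle $V$ on $\Gamma_\C$ \defi{regular} if $H^1(V\otimes\Lambda^{-1})=0$. This is $0$-regularity in the sense of Castelnuovo and Mumford \cite[Lecture~14]{Mumford}, so it implies that $V$ is globally generated and that $H^1(V)=0$. An extension of regular bundles is regular.

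\begin{lemma}\label{lem:mult}
If $V$ and $W$ are regular, then $H^0(V)\otimes H^0(W)\to H^0(V\otimes W)$ is surjective.
\end{lemma}

\begin{proof}
On the ambient projective space, the kernel of $H^0(V)\otimes\O\to V$ is $1$-regular, so it is a quotient of a sum of copies of $\O(-1)$. Hence the kernel of $H^0(V)\otimes W\to V\otimes W$ is a quotient of a sum of copies of $W\otimes\Lambda^{-1}$. As we are on a curve, its $H^1$ vanishes.
\end{proof}

Put $\mu=d^2/2$, which is even, and let $\epsilon\in\{0,1\}$ be congruent to $d/2$ modulo $2$. We have $\chi(\O_\Gamma)=3d/2-\mu$. So the degrees of quaternionic line bundles on $\Gamma$ are the integers congruent to $\epsilon$. Since $3d/2-\deg\Lambda\ge2$, every line bundle $L$ satisfies
\begin{equation}\label{eqn:slack}
\deg L\ge\mu-2\quad\Longrightarrow\quad\chi(L\otimes\Lambda^{-1})\ge0 .
\end{equation}

Finally, we fix three effective divisors $R_1,R_2,R_3$ on $\Gamma$. If $\epsilon=0$, they are zero. If $\epsilon=1$, they are distinct smooth closed points; when $d=2$ we take the points cut out by $x$, $y$ and $z$. By the two parts of Lemma~\ref{lem:curve}, there are quaternionic line bundles $P_i$ of degree $\mu-\epsilon$ with real isomorphisms
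\begin{equation}\label{eqn:P}
P_i^2\cong\sN(-R_i),\qquad i=1,2,3 .
\end{equation}

\section{Definition and properties of modifications along $\Gamma$}\label{sec:mod}

In this section we change a bundle along $\Gamma$ by elementary transformations; see \cite[\S5.2]{HL} for their basic properties.

\begin{definition}
Let $E$ be a normalized quaternionic bundle, let $Q$ be a quaternionic line bundle on $\Gamma$, and let $s$ be a nowhere vanishing real section of $E\otimes Q$. Let $K$ be the kernel of the surjection $E\to Q$ given by $w\mapsto s\wedge w$. The \defi{modification} of $E$ by $(Q,s)$ is $E'=K(d/2)$.
\end{definition}

The bundle $E'$ is quaternionic and normalized, and it equals $E(d/2)$ over $X$. We have
\begin{equation}\label{eqn:c2}
c_2(E')=c_2(E)+\deg Q-d^2/4 .
\end{equation}
Let $\gamma$ be a local equation of $\Gamma$, and let $e_1,e_2$ be a local frame of $E$ such that $e_1|_\Gamma$ spans the image of $s$. Then $K$ has the frame $e_1,\gamma e_2$. There is an exact sequence
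\begin{equation}\label{eqn:K}
0\to Q\otimes\sN^{-1}\to K|_\Gamma\to Q^{-1}\to0,
\end{equation}
in which the subbundle is spanned by $\gamma e_2$.

We say that a normalized bundle has \defi{type $b$} if its restriction to $\Gamma$ is an extension of $B^{-1}$ by $B$, for a quaternionic line bundle $B$ of degree $b$. By \eqref{eqn:K}, the bundle $E'$ has type $\deg Q-\mu$, with $B=Q(-d/2)$.

If $E\otimes Q$ is regular, then a suitable $s$ exists. Indeed, a general section of a globally generated bundle of rank $2$ on a curve vanishes nowhere, and the real sections are Zariski dense. Moreover $H^1(E\otimes Q)=0$, so $s$ extends to every family through $E$, and so does the modification.

\begin{definition}
A stable normalized quaternionic bundle $E$ is \defi{prepared} if it has type $\epsilon$ and $E\otimes P_i$ is regular for $i=1,2,3$.
\end{definition}

\begin{proposition}\label{prop:prepare}
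Let $(E_t)$ be a family of normalized quaternionic bundles, defined near $t=0$. There are an integer $k$ and a family $(E'_t)$, defined near $t=0$, such that $E'_0$ is prepared and $E'_t$ is isomorphic to $E_t(k)$ over $X$ for every $t$.
\end{proposition}

By \eqref{eqn:P}, a section $s$ of $E\otimes P_i$ gives a section $s^2$ of $\g\otimes\sN(-R_i)\subseteq\g\otimes\sN$. When $s$ is real and vanishes nowhere, we call $s^2$ an \defi{admissible} section of $\g\otimes\sN=\g(\Gamma)/\g$. The next two propositions say that there are many admissible sections, and that each of them is tangent to a deformation which changes nothing over $X$.

\begin{proposition}\label{prop:span}
Let $E$ be prepared. The admissible sections span $H^0(\g\otimes\sN)$, and for every $k\ge1$ the bracket
\[
H^0(\g\otimes\sN)\otimes H^0(\g\otimes\sN^k)\to H^0(\g\otimes\sN^{k+1})
\]
is surjective.
\end{proposition}

\begin{proposition}\label{prop:move}
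Let $E$ be prepared, with universal family $\sE$ over $T$, and let $v$ be an admissible section. Over a neighborhood of $(0,0)$ in $T\times\R$ there is a family of normalized quaternionic bundles $\sE_{t,\tau}\subseteq\sE_t(\Gamma)$ with the following properties.
\begin{enumerate}
\item We have $\sE_{t,0}=\sE_t$, and $\sE_{t,\tau}=\sE_t$ over $X$.
\item Near each point of $\Gamma_\C$, the bundle $\sE_{t,\tau}$ has a frame $e_1,\ e_2+\tau(a/\gamma)e_1$. Here $e_1,e_2$ is a frame of $\sE_t$ and $a$ is a holomorphic function, all depending analytically on $(t,\tau)$.
\item At $(t,\tau)=(0,0)$, the map $e_1\mapsto0$, $e_2\mapsto(a/\gamma)e_1$ represents $v$.
\end{enumerate}
\end{proposition}

The rest of this section contains the three proofs.

\begin{proof}[Proof of Proposition~\ref{prop:prepare}]
It suffices to pass from $E_0$ to a prepared bundle by modifications for which $E\otimes Q$ is regular. First take $Q$ of very large degree. The result has $c_2>0$, and has type $b\ge\epsilon+2$ with $b\equiv\epsilon\pmod2$.

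Suppose that we have reached a bundle $E$ of type $b\geq\epsilon+2$, with subbundle $B$. If $\deg Q=\mu+b-2$, then $B\otimes Q$ and $B^{-1}\otimes Q$ have degree at least $\mu-2$. By \eqref{eqn:slack} and Lemma~\ref{lem:generic}, we can choose $Q$ so that both are regular. Then $E\otimes Q$ is regular, and the modification has type $b-2$. We repeat this until the type is $\epsilon$.

At the last step the new subbundle $B'=Q(-d/2)$ has degree $\epsilon$. The six bundles $(B')^{\pm1}\otimes P_i$ therefore have degree at least $\mu-2\epsilon\geq\mu-2$. In that application of Lemma~\ref{lem:generic} we require them to be regular as well. The final bundle $E'_0$ then has $E'_0\otimes P_i$ regular. Every step increases $c_2$, by \eqref{eqn:c2}, so $E'_0$ is stable by Lemma~\ref{lem:stable}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:span}]
The bundle $\g|_\Gamma=\Sym^2E|_\Gamma$ has a filtration whose quotients $B^2$, $\O$ and $B^{-2}$ are real line bundles of degree at least $-2$. We have $\deg(\omega_\Gamma\otimes\sN^{-1})=-3d$. By duality it follows that
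\begin{equation}\label{eqn:vanish}
H^1(\g\otimes\sN^k\otimes L^{-1})=0
\end{equation}
for $k\ge1$ and every real or quaternionic line bundle $L$ with $\deg L<3d-2$.

In particular $\g\otimes\sN^k$ is regular. The bracket $\g\otimes\g\to\g$ is a split surjection, because it is so for representations of $\operatorname{SL}_2$. The second assertion now follows from Lemma~\ref{lem:mult}.

The nowhere vanishing real sections of $E\otimes P_i$ form a nonempty open set of real sections. Their squares thus span the image of $\Sym^2H^0(E\otimes P_i)$, which is $H^0(\g\otimes\sN(-R_i))$ by Lemma~\ref{lem:mult}. This proves the first assertion if $\epsilon=0$.

Suppose that $\epsilon=1$ and $d>2$. Then \eqref{eqn:vanish} applies to $L=\O(R_1+R_2)$, and so the subspaces for $i=1$ and $i=2$ together span $H^0(\g\otimes\sN)$. If $d=2$, then $\g\otimes\sN$ is a sum of line bundles of degree at least $2$ on $\P^1$. The equations of $R_1,R_2,R_3$ form a basis of $H^0(\O_{\P^1}(2))$, so the three subspaces span.
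\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:move}]
Write $v=s^2$ with $s\in H^0(E\otimes P)$, where $P^2\cong\sN(-R)$. Let $r$ be the canonical section of $\O(R)$. We will modify $\sE_t$ once, and then undo the modification in a slightly different way. There is an obstruction to this in $H^1(\O_\Gamma)$, which we remove by varying $P$.

Exponentiating cocycles gives a family $L_\alpha$ of real line bundles on $\Gamma$, parametrized by real $\alpha\in H^1(\O_\Gamma)$. It has $L_0=\O$, and its Kodaira--Spencer map at $0$ is the identity. Put $Q_\alpha=P\otimes L_\alpha$. Since $H^1(E\otimes P)=0$, the section $s$ extends to an analytic family of nowhere vanishing real sections of $\sE_t\otimes Q_\alpha$. Let $K_{t,\alpha}$ be the kernel of the resulting map $\sE_t\to Q_\alpha$. Tensoring \eqref{eqn:K} with $Q_\alpha(R)$ gives an exact sequence of real bundles
\[
0\to L_\alpha^2\to V_{t,\alpha}\to\O(R)\to0,\qquad V_{t,\alpha}=K_{t,\alpha}|_\Gamma\otimes Q_\alpha(R).
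\]
We claim that there are real $\alpha=\alpha(t,\tau)$ and $u=u(t,\tau)\in H^0(V_{t,\alpha})$, analytic in $(t,\tau)$, such that $u$ maps to $\tau r$ and
\[
\alpha(t,0)=0,\qquad u(t,0)=1\in H^0(L_0^2).
\]

To see this, choose a real effective divisor $Z$ in the smooth locus of $\Gamma$ with $H^1(\O(Z))=0$. Let $\mathcal M$ be the set of real $(t,\tau,\alpha,u)$ such that $u\in H^0(V_{t,\alpha}(Z))$ maps to $\tau r$. Since $H^1(L_\alpha^2(Z))=0$ for small $\alpha$, the set $\mathcal M$ is an affine bundle over the space of $(t,\tau,\alpha)$. The polar part $\Pi$ of $u$ along $Z$ lies in $H^0(L_\alpha^2(Z)/L_\alpha^2)$, and we want to solve $\Pi=0$.

At the point $(0,0,0,1)$, the derivative of $\Pi$ with respect to $u$ is the map
\[
H^0(\O(Z))\to H^0(\O(Z)/\O),
\]
whose cokernel is $H^1(\O_\Gamma)$. The derivative in a direction $\dot\alpha$, taken in this cokernel, is the obstruction to extending the section $1$ to $L_\alpha^2$ to first order. That obstruction is $\pm2\dot\alpha$. So $\Pi$ is a submersion in the variables $(\alpha,u)$ alone. Near our point, its zero set is therefore a manifold that submerses onto the space of $(t,\tau)$. This manifold contains the points $(t,0,0,1)$, and a local section through those points proves the claim.

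For small $(t,\tau)$ the section $u$ vanishes nowhere, so it spans a quaternionic line subbundle of $K_{t,\alpha}|_\Gamma$. Let $K'\subseteq K_{t,\alpha}$ be the preimage of this subbundle, and set $\sE_{t,\tau}=K'(\Gamma)$. In the local notation of \eqref{eqn:K}, the subbundle is spanned by $\gamma e_2+\tau ae_1$, where $a$ is a unit times a local expression for $r$. Thus $K'$ has the frame $\gamma e_1,\ \gamma e_2+\tau ae_1$. This gives (1) and (2), and shows that $\det\sE_{t,\tau}=\det\sE_t$.

At $(0,0)$, the map in (3) is the composite
\[
E\to P\xrightarrow{\ r\ }P^{-1}\otimes\sN\to E\otimes\sN,
\]
whose outer arrows are given by $s$. This is $v$, up to a sign that we absorb into $\tau$.
\end{proof}

\section{Constancy in families}\label{sec:rigid}

The following theorem is the main step of the paper.

\begin{theorem}\label{thm:rigid}
All members of a family of quaternionic bundles over a connected real analytic manifold are isomorphic over $X$.
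\end{theorem}

\begin{proof}
The statement is local on the base. After twisting and applying Proposition~\ref{prop:prepare}, it suffices to treat the universal family $\sE$ over $T$ at a prepared bundle $E$.

Choose a basis of $H^0(\g\otimes\sN)$ consisting of admissible sections. For $v$ in this basis, the family of Proposition~\ref{prop:move} is induced by a real analytic map $h_v(t,\tau)$ to $T$. We have $h_v(t,0)=t$, and the bundles at $t$ and at $h_v(t,\tau)$ are isomorphic over $X$. Let $\xi_v=\partial_\tau h_v|_{\tau=0}$. By Lemma~\ref{lem:orbit} in the Appendix, it is enough to show that the vector fields $\xi_v$ and their iterated brackets span the tangent space of $T$ at $0$.

We compute these brackets by lifting the vector fields to $\sE$. A \defi{lift of order $k$} of a vector field $\xi$ on $T$ is a real additive map $\nabla\colon\sE\to\sE(k\Gamma)$ such that
\[
\nabla(\varphi w)=\xi(\varphi)w+\varphi\nabla w
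\]
for local holomorphic functions $\varphi$ on $T_\C\times\P^2(\C)$. In a local frame we have $\nabla=\xi+A$, where the matrix $A$ has a pole of order at most $k$ along $\Gamma$. We also require the trace of $A$ to be holomorphic. A change of frame conjugates $A$ and adds a holomorphic matrix. So at $t=0$ the lift has a well defined polar part
\[
\pi(\nabla)\in H^0\bigl(\g(k\Gamma)/\g\bigr).
\]
The local operators $\nabla-A$ are holomorphic lifts of $\xi$, and their differences on overlaps represent the Kodaira--Spencer class of $\xi$. Hence, up to a fixed sign, the connecting map
\[
\partial\colon H^0\bigl(\g(k\Gamma)/\g\bigr)\to H^1(\g)
\]
sends $\pi(\nabla)$ to the tangent vector $\xi(0)$.

Each $\xi_v$ has a lift $\nabla_v$ of order $1$ with polar part $v$. To construct it, choose a real isomorphism of families $\psi\colon h_v^*\sE\to(\sE_{t,\tau})$, scaled to be the identity for $\tau=0$. For a local section $w$ of $\sE$, regard $\psi(h_v^*w)$ as a section of $\sE_t(\Gamma)$ depending on $\tau$, and put
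\[
\nabla_vw=\partial_\tau\,\psi(h_v^*w)\big|_{\tau=0}.
\]
By Proposition~\ref{prop:move}(2), we can write $\psi(h_v^*w)=b_1e_1+b_2(e_2+\tau(a/\gamma)e_1)$ with holomorphic $b_1,b_2$. So $\nabla_vw$ is congruent to $b_2(a/\gamma)e_1$ modulo $\sE$. Thus the polar part is traceless for every $t$, and $\pi(\nabla_v)=v$ by Proposition~\ref{prop:move}(3).

For two lifts of positive orders $k$ and $l$ we have
\[
[\xi+A,\ \eta+B]=[\xi,\eta]+\xi(B)-\eta(A)+[A,B].
\]
This is a lift of $[\xi,\eta]$ of order $k+l$. The curve $\Gamma$ does not move with $t$, so $\xi(B)$ and $\eta(A)$ have poles of order less than $k+l$. The leading term of the commutator, in $H^0(\g\otimes\sN^{k+l})$, is therefore the bracket of the two leading terms.

By Proposition~\ref{prop:span}, the leading terms of the iterated commutators of $k$ of the $\nabla_v$ span $H^0(\g\otimes\sN^k)$. Using the exact sequences
\[
0\to H^0\bigl(\g((k-1)\Gamma)/\g\bigr)\to H^0\bigl(\g(k\Gamma)/\g\bigr)\to H^0(\g\otimes\sN^k)
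\]
and induction on $k$, we see that the polar parts of the commutators of length at most $k$ span $H^0(\g(k\Gamma)/\g)$. For large $k$ we have $H^1(\g(k\Gamma))=0$, so $\partial$ is surjective. The iterated brackets of the $\xi_v$ thus span $H^1(\g)$ at $0$. They are real, so they span the tangent space of $T$.
\end{proof}

\section{Classification of quaternionic bundles over $X$}\label{sec:class}

To deduce Theorem~\ref{thm:bundles}, we use values of $c_2$ for which the general bundle is presented by a matrix of linear forms.

\begin{proposition}\label{prop:steiner}
Let $n=(e+1)(e+2)$ with $e\ge0$. All normalized quaternionic bundles with $c_2=n$ are isomorphic over $X$.
\end{proposition}

\begin{proof}
Let $W$ be the real vector space of real maps $\sH(-1)^{e+1}\to\sH^{e+2}$, and let $W^\circ$ be the open set of maps that are injective on every fiber.

At a nonreal point of $\P^2$, evaluation maps $W$ onto the space of all complex matrices of size $(2e+4)\times(2e+2)$. The noninjective matrices have real codimension $6$, and the point moves in $4$ real dimensions. At a real point, evaluation maps $W$ onto the quaternionic matrices of size $(e+2)\times(e+1)$. The noninjective ones have real codimension $8$, and the point moves in $2$ real dimensions. So $W\setminus W^\circ$ is a closed semialgebraic set of codimension at least $2$. Hence $W^\circ$ is nonempty and connected.

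Over $W^\circ$, the exact sequences
\begin{equation}\label{eqn:steiner}
0\to\sH(-1)^{e+1}\to\sH^{e+2}\to E(e+1)\to0
\end{equation}
define a family of normalized quaternionic bundles $E$. By Theorem~\ref{thm:rigid}, its members are all isomorphic over $X$. For each of them, $E(e)$ has no cohomology. Since $\chi(E(e))=n-c_2(E)$, they have $c_2=n$, and they are stable by Lemma~\ref{lem:stable}. Thus the Zariski open subset of $M(n)$ on which $E(e)$ has no cohomology is nonempty.

Now let $E$ be any normalized quaternionic bundle with $c_2=n$. It is stable. The base $T$ of its universal family is an open subset of the real locus of the smooth irreducible variety $M(n)$, so it is Zariski dense. By Theorem~\ref{thm:rigid}, we may replace $E$ by a member of this family for which $E(e)$ has no cohomology.

By duality and stability, $H^2(E(e-1))=0$. So $E(e+1)$ is $0$-regular, and it has $2e+4$ independent sections. The kernel $K$ of the evaluation map $H^0(E(e+1))\otimes\O\to E(e+1)$ is $1$-regular. Hence $K(1)$ is a globally generated bundle of rank $2e+2$ with $c_1=0$, and so it is trivial. Choosing bases of $H^0(K(1))$ and $H^0(E(e+1))$ over $\HH$ gives a sequence \eqref{eqn:steiner}. Thus $E$ belongs to the family over $W^\circ$.
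\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bundles}]
After twisting we may assume that $E$ is normalized. Modify $E$ twice. The result is isomorphic over $X$ to $E(d)$, and hence to $E$. In the second modification we may take $Q$ of any sufficiently large degree congruent to $\epsilon$. We have $d^2/4\equiv\epsilon\pmod 2$, and $c_2(E)$ is even. So \eqref{eqn:c2} shows that, for every sufficiently large even $n$, the bundle $E$ is isomorphic over $X$ to a normalized quaternionic bundle with $c_2=n$.

The same is true of $\sH$. Take $n=(e+1)(e+2)$ with $e$ large, and apply Proposition~\ref{prop:steiner}.
\end{proof}

\section{Sums of squares}\label{sec:squares}

We now allow $F$ to be any nonconstant definite form, and we prove the statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) It suffices to show that, for every nonzero nonnegative $f$, there is an $N$ for which $fF^{2N}$ is a sum of four squares. Indeed, the same then holds for all larger $N$, and applying this to $fF$ gives the odd exponents. For this statement we may replace $F$ by a definite irreducible factor, of degree $d$ say.

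An irreducible form that changes sign must divide $f$ to an even power. So $f$ is a square times a product of nonnegative irreducible forms. By Euler's four square identity, we may assume that $f$ is irreducible, of degree $2e$.

Let $D$ be the curve $f=0$. Its real points are minima of $f$, so they are singular points of $D$ and are finite in number. The normalization $\nu\colon\widetilde D\to D$ therefore has no real points. By Lemma~\ref{lem:curve}, there is a quaternionic line bundle $L$ on $\widetilde D$ with a section $s\ne0$. Let $E$ be the kernel of
\[
(s,Js)\colon\sH\to\nu_*L .
\]
The image of this map has no nonzero section with finite support, so $E$ is locally free. The image has rank $1$ on each component of $D_\C$, so the determinant of $E\to\sH$ has divisor $D$. In particular $c_1(E)=-2e$.

By Theorem~\ref{thm:bundles}, there is a real isomorphism $\sH(-e)\to E$ over $X$. Composing with $E\to\sH$ and multiplying by a large power $F^N$, we obtain a real map
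\[
\varphi\colon\sH(-e-Nd)\to\sH
\]
on all of $\P^2$. The real rational function $\det\varphi/(fF^{2N})$ has no zeros or poles on $X$. Its divisor is a multiple of $\Gamma$ of degree zero, so it is a nonzero constant. By Example~\ref{ex:H}, the form $\det\varphi$ is a sum of four squares. The constant is thus positive, and $fF^{2N}$ is a sum of four squares.

(2) For $k\ge4$ this follows from (1). For $k=1$ or $2$, unique factorization over $\R$ or $\C$ shows that $f$ itself is a sum of $k$ squares of forms.

Let $k=3$, and let $f\neq0$ have degree $2e$. Clearing denominators and taking the terms of top degree, we find forms $a,b,c$ and $q\ne0$ with $q^2f=a^2+b^2+c^2$. The matrix
\[
\theta=\frac1q\begin{pmatrix}ia&-b+ic\\ b+ic&-ia\end{pmatrix}
\]
is a real rational map $\sH\dashrightarrow\sH(e)$ with trace $0$ and determinant $f$. Thus $\theta^2=-f$. Let $E$ be the double dual of $\sH+\theta(\sH(-e))$, formed inside the rational sections of $\sH$. It is a quaternionic bundle, and $\theta$ maps $E$ to $E(e)$ without poles.

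By Theorem~\ref{thm:bundles}, the bundle $E$ is isomorphic over $X$ to a twist of $\sH$. This carries $\theta$ to a real map $\theta'\colon\sH\to\sH(e)$ over $X$, again with trace $0$ and determinant $f$. For large $N$, the map $F^N\theta'$ is a traceless matrix of the form \eqref{eqn:matrix}. Its determinant $fF^{2N}$ is therefore a sum of three squares.
\end{proof}

\begin{remark}
The pair $(E,\theta)$ is a sheaf of rank $1$ on the double plane $w^2=-f$. Equivalently, $\theta$ is a binary quadratic form of discriminant $-4f$, as in \cite{Wood}. The proof of (2) follows the classical passage from ideal classes of quadratic rings to sums of three squares of integers. Theorem~\ref{thm:bundles} replaces the fact that the Hurwitz quaternions have class number one.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (1), take $f=1$ in Theorem~\ref{thm:main}(1).

For (2), write the element as $f/F^{2m}$. If it is a sum of $k$ squares in the fraction field, then $fF^{2N}=\sum_{i=1}^k g_i^2$ for some $N$ and some forms $g_i$. The element is then the sum of the squares of the $g_i/F^{m+N}\in A_F$. By Theorem~\ref{thm:main}(1) we can always take $k\le4$. Finally, let $f_0$ be the Motzkin sextic, which is nonnegative but is not a sum of three squares of rational functions \cite{CEP}. Then $z^{4\deg F-6}f_0/F^4$ is a sum of four squares in $A_F$, and not of three.
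\end{proof}

\begin{remark}
Theorem~\ref{thm:main}(1) is sharp in several respects. The Motzkin sextic shows that four cannot be replaced by three. Definiteness of $F$ cannot be weakened to nonnegativity, since Stengle \cite{Stengle} found a nonnegative sextic with no odd power that is a sum of squares. The exponent $N$ cannot be bounded in terms of $F$ and $\deg f$ once $\deg f\ge6$, by \cite{Reznick05}. Finally, the statement fails for forms in four variables with any number of squares, because a nonnegative form can then have a real zero at which every denominator must vanish; see \cite{Benoist}.
\end{remark}

\section{Appendix: Orbits of families of local diffeomorphisms}

The following form of the Chow--Rashevskii theorem \cite{Chow} is a special case of the results of Stefan \cite{Stefan}; see also \cite{Sussmann}. Our families are not flows, so we include the short proof.

\begin{lemma}\label{lem:orbit}
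Let $T$ be a ball around $0$ in a real vector space. Let $h_1,\dots,h_k$ be smooth maps from a neighborhood of $(0,0)\in T\times\R$ to $T$, with $h_i(t,0)=t$. Suppose that the vector fields $\xi_i=\partial_\tau h_i|_{\tau=0}$ and their iterated brackets span the tangent space at $0$. Then every point near $0$ can be reached from $0$ by finitely many of the maps $h_i(\cdot,\tau)$ and their local inverses.
\end{lemma}

\begin{proof}
Shrink the domains so that every $h_i(\cdot,\tau)$ is an open embedding. Applying to $0$ a word of length $m$ in these maps and their inverses gives a smooth map $\Phi(\tau_1,\dots,\tau_m)$, defined on an open subset of $\R^m$. Let $\rho$ be the largest rank of any such map at any point, and suppose that it is attained by $\Phi$ at $\tau^*$.

Follow $\Phi$ by the inverse word, with its parameters held fixed at $\tau^*$. The resulting map $\Psi$ has $\Psi(\tau^*)=0$, and has constant rank $\rho$ near $\tau^*$. So it maps a small neighborhood of $\tau^*$ onto a submanifold $S$ of dimension $\rho$ through $0$, all of whose points can be reached.

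The map $(\tau,\tau')\mapsto h_i(\Psi(\tau),\tau')$ comes from a longer word by fixing some parameters, so it has rank at most $\rho$. Taking $\tau'=0$, we see that $\xi_i$ is tangent to $S$. All iterated brackets of the $\xi_i$ are then tangent to $S$. Hence $\rho=\dim T$, and $S$ is a neighborhood of $0$.
\end{proof}

\end{document}
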